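\documentclass[12pt,oneside,reqno]{amsproc}
\usepackage{geometry,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\tO}{\widetilde O}

\begin{document}

\title{Knotted compact self shrinkers in $\R^4$ and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Closed embedded self shrinkers in $\R^3$ are determined up to isotopy by their diffeomorphism type. We show that this fails in every higher dimension. For each $g\ge2$ the product of a genus $g$ surface with a circle embeds in $\R^4$ as a self shrinker both in the standard way and in a knotted way, and the two embeddings bound diffeomorphic regions. For each $n\ge3$, there are $n$-manifolds which embed in $\R^{n+1}$ as self shrinkers in arbitrarily many isotopy classes. The same holds for minimal hypersurfaces of round spheres, so Lawson's unknottedness theorem is also special to surfaces.
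\end{abstract}
\maketitle

\section{Introduction.}

A hypersurface $M^n\subset\R^{n+1}$ is a self shrinker if
\begin{equation}
H=\tfrac12\langle x,\nu\rangle .
\end{equation}
Self shrinkers model the singularities of mean curvature flow, so one wants to know how they can sit in space. For $n=2$ they cannot be knotted. Mramor and Wang \cite{MW} proved that closed embedded self shrinkers of the same genus are isotopic, as Lawson \cite{L} had proved for minimal surfaces in $S^3$. Mramor \cite{Mr} and Chu and Franz \cite{CF} extended this to noncompact shrinkers of finite topology. The geometric rigidity conjectured in \cite{MW} is false, since Palasek \cite{P} has found a shrinking torus without rotational symmetry. Self expanders in $\R^3$ can be knotted \cite{MW2}.

For $n\ge3$ there are closed examples due to Angenent \cite{A}, McGrath \cite{McG} and Riedler \cite{R}. Kapouleas and Zou \cite{KZ} realized infinitely many connected sums of copies of $S^1\times S^2$, both as shrinkers in $\R^4$ and as minimal hypersurfaces in $S^4$. T. Wang \cite{TW} embedded minimally in $S^4$ the product of a circle with any orientable surface of odd genus. Diffeomorphic but noncongruent minimal hypersurfaces occur among the Clifford isoparametric families \cite{QW}. To our knowledge it has remained open whether the theorems of \cite{L,MW} hold in higher dimensions. We show that they do not. Let $\Sigma_g$ denote the closed orientable surface of genus $g$, and $H_g$ the handlebody it bounds.

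\begin{thm}\label{main}
For every $g\ge2$ there are closed embedded self shrinkers $M_0,M_1\subset\R^4$ with the following properties.
\begin{enumerate}
\item Both are diffeomorphic to $\Sigma_g\times S^1$ and bound regions diffeomorphic to $H_g\times S^1$. Their exteriors in $S^4=\R^4\cup\{\infty\}$ are homotopy equivalent.
\item $M_0$ is isotopic to the spin of the standard surface of genus $g$.
\item $M_1$ is not isotopic to the spin of any surface. In particular it is not isotopic to $M_0$.
\end{enumerate}
Each of the two isotopy classes contains infinitely many noncongruent self shrinkers.
\end{thm}

\begin{thm}\label{many}
Let $n\ge3$ and $N\ge2$. For infinitely many $g$ there are $N$ closed embedded self shrinkers in $\R^{n+1}$, all diffeomorphic to $\#_g(S^1\times S^{n-1})$, no two of which are isotopic.
\end{thm}

\begin{thm}\label{sphere}
Theorems \ref{main} and \ref{many} also hold for closed embedded minimal hypersurfaces of the round spheres $S^4$ and $S^{n+1}$.
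\end{thm}

Together with \cite{L,MW} these settle the question in all dimensions:

\begin{cor}
Let $n\ge2$. Closed embedded self shrinkers in $\R^{n+1}$ are determined up to isotopy by their diffeomorphism type if and only if $n=2$. The same is true of closed embedded minimal hypersurfaces in $S^{n+1}$.
\end{cor}

Here the \textbf{spin} of a closed surface $F\subset(0,\infty)\times\C$ is the hypersurface $\{(e^{i\vartheta}x,y):(x,y)\in F,\ \vartheta\in\R\}$ of $\C^2=\R^4$. Isotopic means smoothly ambiently isotopic. Whenever we claim that two hypersurfaces are not isotopic, we prove that no diffeomorphism of $S^{n+1}=\R^{n+1}\cup\{\infty\}$ takes one to the other, so the position of $\infty$ plays no role.

All the examples are made by joining two nearby copies of the round sphere with catenoidal necks along a submanifold $K$. We use the equivariant reduction of Hsiang and Lawson \cite{HL} and the linearized doubling method of Kapouleas \cite{K} and Kapouleas and McGrath \cite{KM}, which was first used for hypersurfaces in \cite{KZ}. Rings of necks, tilted catenoids, and the measurement of mismatch by affine functions all come from those papers. What is new is the choice of $K$, which has components of different kinds and lets us change the embedding without changing the manifold. The existing gluing theorems do not cover these configurations, so we give a full proof.

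\section{Doubling the round sphere.}

We treat both ambient spaces at once. Give $S^n\times\R$ the product metric, and call a hypersurface $f$-minimal if it is critical for $\int e^{-f(t)}$. The conformal maps $(x,t)\mapsto\sqrt{2n}\,e^tx$ and $(x,t)\mapsto(x\operatorname{sech}t,\tanh t)$ take $f$-minimal hypersurfaces to self shrinkers and to minimal hypersurfaces of $S^{n+1}$ when, respectively,
\[
f(t)=\tfrac n2(e^{2t}-1)-nt,\qquad f(t)=n\log\cosh t .
\]
In both cases $f(0)=f'(0)=0$, and $V=f''(0)$ is $2n$ or $n$. We write $\HH$ for the weighted mean curvature. For a graph $t=u$ with its upward normal,
\begin{equation}\label{graph}
\HH=\operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}+\frac{f'(u)}{\sqrt{1+|\nabla u|^2}},
\end{equation}
whose linearization at $u=0$ is $L=\Delta_{S^n}+V$.

Write points of $S^n$ as $(z,y)\in\C\times\R^{n-1}$, with $|z|=\sin\alpha$ and $\alpha\in[0,\pi/2]$. There are two cases.
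\begin{enumerate}
\item[(I)] $n=3$ and $y\in\C$. The integer $g\ge1$ is fixed and the integer $q$ is large. The circle $G$ acts by $(e^{i\vartheta}z,e^{iq\vartheta}y)$. Put $j=gq$, $k=1$ and $\beta=1/q$.
\item[(II)] $n\ge3$. The integer $k\ge1$ is fixed and the integer $j$ is large. The group $G=O(n-1)$ acts on $y$. Put $\beta=0$.
\end{enumerate}
Let $\Gamma$ be generated by $G$, the rotation $z\mapsto e^{2\pi i/j}z$, and the involution $(\bar z,\bar y)$ in case (I) or $(\bar z,y)$ in case (II). It acts trivially on $t$.

\begin{thm}\label{doubling}
For all large $j$ there is a closed embedded $\Gamma$-invariant $f$-minimal hypersurface which is equivariantly isotopic to $\partial(E\times[-1,1])$, with corners rounded. Here $E$ is the complement in $S^n$ of an open tubular neighborhood of a submanifold $K$, which consists
\begin{enumerate}
\item[(I)] of the circle $\{z=0\}$ and $g$ other orbits of $G$;
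\item[(II)] of the $j$ points $(e^{2\pi il/j},0)$ and $kj$ spheres $\{z=z_l\}$, where $0<|z_l|<1$ and the $z_l$ have distinct arguments.
\end{enumerate}
The maximum of its curvature tends to infinity with $j$.
\end{thm}

The rest of this section proves Theorem \ref{doubling}. Constants $c,C$ and the symbols $O(\cdot)$, $o(1)$ are uniform in $j$ and in the parameters introduced below. We write $A\lesssim B$ if $A\le j^CB$. The necks will have size $\tau\le e^{-cj}$, so any positive power of $\tau$ absorbs the losses hidden in $\lesssim$.

\medskip
\noindent\textbf{The slice.}
Let $D=\{y\in(0,\infty)e_1\}\subset S^n$, with polar coordinates $\alpha$ and $\theta=\arg z$. Invariant objects on $\{y\ne0\}$ correspond to objects on $D$ invariant under $\theta\mapsto\theta+2\pi/j$ and $\theta\mapsto-\theta$. The quotient metric $h$ on $D$, and the volume $W$ of the orbits up to a constant factor, are
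\[
h=d\alpha^2+b^2d\theta^2,\qquad b^{-2}=\frac1{\sin^2\alpha}+\frac{\beta^2}{\cos^2\alpha},\qquad W=\frac\mu b,\qquad \mu=\sin\alpha\cos^{n-2}\alpha .
\]
Both $h$ and $W$ are smooth on $D$, including at $\alpha=0$, and depend smoothly on $\beta\in[0,1]$. The local projections to $D$ along orbits, $ze^{-i\beta\arg y}$ or $z$, have uniformly bounded derivatives away from $\{y=0\}$. Thus local norms of invariant functions may be computed there either on $S^n$ or on $D$. For such functions
\begin{equation}\label{conj}
Lu=W^{-1}\operatorname{div}_h(W\nabla u)+Vu=W^{-1/2}(\Delta_h+U)(W^{1/2}u),
\end{equation}
where $U=V-W^{-1/2}\Delta_hW^{1/2}$. We also use the conformal coordinate $\zeta=\theta+is$, with $ds=d\alpha/b$, in which $h=b^2|d\zeta|^2$.

The first eigenvalues of $-\Delta_{S^n}$ are $0,n,2n+2$, and no nonzero linear function is $\Gamma$-invariant. Hence $L$ is invertible on invariant functions, with $L^p$ and Schauder estimates independent of $j$.

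On functions of $\alpha$ alone, $Lu=\mu^{-1}(\mu u')'+Vu$. Let $u_0,u_1$ be the solutions of $Lu=0$ which are regular and equal to $1$ at $\alpha=0$ and $\alpha=\pi/2$ respectively.

\begin{lem}\label{radial}
There is an interval $[a_1,a_2]\subset(0,\pi/2)$ such that, for all $a$ in a neighborhood of it, the Green's function
\[
\GG(\alpha,a)=\frac{u_0(\min\{\alpha,a\})\,u_1(\max\{\alpha,a\})}{(u_0u_1'-u_0'u_1)(a)}
\]
is positive for $\alpha\in[0,\pi/2]$, and such that
\[
Y=\frac{u_0'/u_0+u_1'/u_1+W'/W}{u_1'/u_1-u_0'/u_0}
\]
satisfies $Y(a_1)>0>Y(a_2)$ for all $\beta\in[0,1]$.
\end{lem}

\begin{proof}
The spherical harmonic $2-(n+1)\sin^2\alpha$ has a single zero $\alpha_0$. So both sides of $\{\alpha=\alpha_0\}$ have first Dirichlet eigenvalue $2n+2>V$. It follows that $u_0>0$ on $[0,\alpha_0]$ and $u_1>0$ on $[\alpha_0,\pi/2]$. As long as $u_0>0$, the function $\mu u_0'$ is negative and decreasing. Since $1/\mu$ is not integrable at $\pi/2$, $u_0$ has a first zero $\alpha_+\in(\alpha_0,\pi/2)$. Likewise $u_1$ has a last zero $\alpha_-\in(0,\alpha_0)$. The constant $\mu(u_0u_1'-u_0'u_1)$ is positive, as one sees at $\alpha_-$. So $\GG>0$ for $a\in(\alpha_-,\alpha_+)$. Finally $Y\to1$ at $\alpha_-$ and $Y\to-1$ at $\alpha_+$, uniformly in $\beta$.
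\end{proof}

\noindent\textbf{The parameters.}
Let $\Xi'$ be the real vector space of $k$-periodic complex sequences with $\xi_{-l}=-\overline{\xi_l}$. Let $\Xi$ be the subspace where the sum over a period vanishes. Then $\Xi'=\Xi\oplus i\R$, the last summand consisting of constant sequences. The formula
\[
\mathcal S(\xi)_l=\sum_{\substack{m\bmod k\\ m\not\equiv l}}\cot\Big(\frac{\pi(l-m)}k+\frac{\xi_l-\xi_m}2\Big)
\]
defines a map from a neighborhood of $0$ in $\Xi$ to $\Xi$, because $\cot$ is odd. We have $\mathcal S(0)=0$ and
\[
(d\mathcal S_0\,\xi)_l=-\tfrac12\sum_{m\not\equiv l}\csc^2\big(\pi(l-m)/k\big)(\xi_l-\xi_m),
\]
which is negative definite on $\Xi$. Fix a small $\epsilon_0>0$ such that $0$ is the only zero of $\mathcal S$ in $\{|\xi|\le\epsilon_0\}$. (If $k=1$ then $\Xi=0$.)

Given $a\in[a_1,a_2]$ and $\xi\in\Xi$ with $|\xi|\le\epsilon_0$, we place necks at the following \emph{centers} $p$. The number $\kappa_p$ is the codimension in $S^n$ of the orbit of $p$.
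\begin{itemize}
\item The $kj$ \emph{ring centers} $\zeta_l=(2\pi l/k+\xi_l)/j+is(a)\in D$. Here $\kappa_p=2$, and we put $\bar\alpha_p=a$.
\item In case (I), the \emph{pole} $z=0$ of $D$. Here $\kappa_p=2$ and $\bar\alpha_p=0$.
\item In case (II), the points $(e^{2\pi il/j},0)\in S^n$. Here $\kappa_p=n$ and $\bar\alpha_p=\pi/2$.
\end{itemize}
Distinct centers are at distance at least $c/j$. Their $G$-orbits form a submanifold $K$ as in Theorem \ref{doubling}. In case (I), note that each orbit through a ring center meets $D$ in $q$ points.

All families indexed by the centers will be $\Gamma$-equivariant, and a subscript $l$ refers to the ring center $\zeta_l$. Given numbers $|\sigma_p|\le\frac12$, put
\[
\lambda_p^0=\frac{\GG(\bar\alpha_p,a)}{b(a)},\qquad\lambda_p=(1+\sigma_p)\lambda_p^0,\qquad\Lambda=j\sum_{l\bmod k}\lambda_l,\qquad\tau=e^{-\Lambda}.
\]
Then $cj\le\Lambda\le Cj$. Let $c_n=\int_1^\infty(x^{2n-2}-1)^{-1/2}dx$. The waist radius $\tau_p$ of the neck at $p$, and its asymptotic height $\Theta_p$, are
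\[
\begin{array}{lll}
\tau_p=\lambda_p\tau,&\Theta_p=\tau_p\log(2r_p/\tau_p)&\text{if }\kappa_p=2,\\[2pt]
\tau_p=\Lambda\lambda_p\tau/c_n,&\Theta_p=c_n\tau_p&\text{if }\kappa_p=n .
\end{array}
\]

To define $r_p$ we choose coordinates. If $\kappa_p=2$, put $\gamma_p=\frac W{W(p)}e^{-f}(h+dt^2)$ on $D\times\R$, and $e_p=(W(p)/W)^{1/2}$. If $\kappa_p=n$, put $\gamma_p=e^{-2f/n}(g_{S^n}+dt^2)$ on $S^n\times\R$, and $e_p=1$. For an invariant hypersurface, $\HH$ equals the mean curvature in $\gamma_p$ up to a smooth positive factor. Since $f'(0)=0$, the hypersurface $\{t=0\}$ is totally geodesic for $\gamma_p$. Let $X\in\R^{\kappa_p}$ be $\gamma_p$-normal coordinates on it centered at $p$. Let $r_p=|X|$, and let $(X,T)$ be the corresponding Fermi coordinates. Then
\begin{equation}\label{fermi}
\gamma_p=\delta+O(|X|^2+T^2),\qquad t=e_pT+O(T^2),
\end{equation}
and the point $(X,T)$ lies vertically over $X+O(T^2)$.

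The last parameter is a family $\ell=(\ell_p)$ of affine functions of $X$ with $|\ell|\le\tau$. At a ring center we record an affine function by its value and its $\zeta$-derivative at $p$. At the other centers, equivariance forces it to be constant. So $(a,\xi,\sigma,\ell/\tau)$ ranges over a product $\mathcal P$ of closed balls which does not depend on $j$.

Finally, put
\[
d=j^{-2},\qquad\rho=\tau^{1/4},\qquad r=\min\{d,\min_pr_p\}.
\]
We write $u=\tO(F)$ if $|\nabla^iu|\lesssim Fr^{-i}$ for each $i$.

\medskip
\noindent\textbf{The linear model.}
Let $\varphi$ be the invariant function on $S^n$ which is smooth and satisfies $L\varphi=0$ away from the codimension two part of $K$, and which satisfies on $D$
\[
L\varphi=2\pi\sum_{\kappa_p=2}\tau_p\delta_p ,
\]
where the $\delta_p$ are taken with respect to $h$. It exists and is unique because $L$ is invertible.

\begin{lem}\label{green}
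Where $r\ge\rho$ we have $\varphi=\tO(\tau)$ and $\varphi\ge cj\tau$. There are affine functions $A_p$ with $|A_p|\lesssim\tau$ such that
\begin{equation}\label{expansion}
\varphi/e_p=\Theta_p+A_p+\tO(\tau r^{7/4})\qquad\text{for }r_p\le4d .
\end{equation}
They satisfy
\begin{align}
\frac{A_p(0)}{\Lambda\tau}&=-\sigma_p\lambda_p^0+o(1),\label{value}\\
\frac{4\,\partial_\zeta A_l}{j\tau}&=\sum_{\substack{m\bmod k\\ m\not\equiv l}}\lambda_m\cot\Big(\frac{\pi(l-m)}k+\frac{\xi_l-\xi_m}2\Big)-i\frac\Lambda jY(a)+o(1).\label{force}
\end{align}
\end{lem}

\begin{proof}
Let
\[
\Phi(\zeta)=\log|2\sin(j\zeta/2)|-j|s|/2=\log|1-e^{ij\theta-j|s|}| .
\]
Its flat Laplacian is $2\pi\sum_m\delta_{2\pi m/j}-j\delta(s)$. Let $\alpha_l=a+O(1/j)$ and $s_l$ be the coordinates of $\zeta_l$. Let $\chi(\alpha)$ be a fixed cutoff, supported in $(0,\pi/2)$ and equal to $1$ near $[a_1,a_2]$. In case (I), let $G_*$ be the multiple of $u_1$ with $G_*=\log\alpha+O(1)$ at the pole, and let $\tau_*$ be the waist radius there. In case (II) put $\tau_*G_*=0$. Define $R$ by
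\begin{equation}\label{ansatz}
\varphi=\sum_{l\bmod k}\tau_l\Big(\frac{j\,\GG(\alpha,\alpha_l)}{b(\alpha_l)}+\chi\,e_l\,\Phi(\zeta-\zeta_l)\Big)+\tau_*G_*+R .
\end{equation}
Apply $L$, using \eqref{conj}. The point masses agree. The measures on the circles $\{\alpha=\alpha_l\}$ cancel, because $b^{-2}\delta(s-s_l)=b^{-1}\delta(\alpha-\alpha_l)$. What is left is
\[
LR=-\sum_l\tau_le_l\big(U\chi+[\Delta_h,\chi]\big)\Phi(\zeta-\zeta_l).
\]
Now $\Phi$ is bounded in every $L^p$ with $p<\infty$, and it is exponentially small in $C^1$ where $\chi$ is not constant. Hence $\|R\|_{C^1(S^n)}\le C\tau$.

In particular
\begin{equation}\label{rough}
\varphi=\Lambda\tau\,\frac{\GG(\alpha,a)}{b(a)}+\sum_{\kappa_p=2,\ r_p\le d}e_p\tau_p\log r_p+O(\tau\log j).
\end{equation}
If $\kappa_p=2$ and $\rho\le r_p\le d$, this is at least $\Lambda\tau(\lambda_p^0-\lambda_p/4-o(1))\ge cj\tau$. Elsewhere in $\{r\ge\rho\}$ the lower bound follows from $\GG>0$. Also $|\varphi|\lesssim\tau$ on $\{r\ge\rho/2\}$, so interior estimates give $\varphi=\tO(\tau)$ on $\{r\ge\rho\}$.

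If $\kappa_p=n$, then $\varphi$ is smooth and $\lesssim\tau$ on a ball of fixed radius about $p$, and \eqref{expansion} is Taylor's theorem. Let $\kappa_p=2$. By \eqref{conj} and the conformal invariance of the Laplacian in two dimensions, $\psi=\varphi/e_p$ satisfies $\Delta\psi+U_p\psi=2\pi\tau_p\delta_p$ on $\{r_p\le c/j\}$. Here $\Delta$ is the Laplacian of $\gamma_p|_{t=0}$, and $U_p$ is smooth with uniform bounds. In normal coordinates $\Delta\log r_p=2\pi\delta_p+O(1)$. So $\psi-\Theta_p$ and its Laplacian are both $\lesssim\tau$ in $L^8$. The embedding $W^{2,8}\subset C^{1,3/4}$ gives $A_p$ and the pointwise bound in \eqref{expansion}. Schauder estimates on dyadic annuli give the bounds on derivatives.

Formula \eqref{value} follows from \eqref{rough}. Indeed $\tau_p\log(2/\tau_p)=\Lambda\lambda_p\tau+O(\tau)$ if $\kappa_p=2$, and $\Theta_p=\Lambda\lambda_p\tau$ if $\kappa_p=n$.

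For \eqref{force}, regard functions of $\alpha$ as functions of $s$, and put
\[
\mathcal K(s,s')=\Big(\frac{W(s)}{W(s')}\Big)^{1/2}\frac{\GG(s,s')}{b(s')}-\frac{|s-s'|}2 .
\]
The jumps of the two terms cancel, so $\partial_s\mathcal K$ is continuous. Averaging the one sided derivatives shows that it equals $Y/2$ on the diagonal. Near $\zeta_l$, up to an error $O(\tau)$ in $C^1$, \eqref{ansatz} reads
\[
\frac\varphi{e_l}=\sum_{m\bmod k}\tau_m\Big(\frac{W(s_m)}{W(s_l)}\Big)^{1/2}\Big(\log\Big|2\sin\frac{j(\zeta-\zeta_m)}2\Big|+j\mathcal K(s,s_m)\Big).
\]
We have $\log r_l=\log|\zeta-\zeta_l|+\text{const}+O(|\zeta-\zeta_l|)$. So the logarithm with $m=l$ contributes only $O(\tau)$ to $\partial_\zeta A_l$. Applying $2\partial_\zeta=\partial_\theta-i\partial_s$ at $\zeta_l$ to the other logarithms gives $\frac j2\cot\frac{j(\zeta_l-\zeta_m)}2$. Applying it to $j\mathcal K$ gives $-\frac{ij}2(Y(a)+o(1))$. This proves \eqref{force}.
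\end{proof}

\noindent\textbf{The initial hypersurface.}
Let $B=(B_p)$ be a family of affine functions. There are solutions $\widehat B_p$ of $L\widehat B_p=0$ near $p$, linear and equivariant in $B$, with $\widehat B_p/e_p=B_p+O(|B|r_p^2)$. To find them, solve the Dirichlet problem with affine boundary values on a small ball $\{r_p\le r_0\}$ of fixed radius. After rescaling the ball, the map from the boundary values to the $1$-jet at $p$ is close to the identity, so it can be inverted. Let $\chi_p$ be a cutoff at scale $d$, equal to $1$ for $r_p\le d$ and to $0$ for $r_p\ge2d$. Put
\[
\EE B=\sum_p\chi_p\widehat B_p,\qquad w(B)=L\EE B,\qquad u^\pm=\varphi-\EE(A\mp\ell).
\]
Then $w(B)$ is supported in the annuli $d\le r_p\le2d$, and $Lu^\pm=-w(A\mp\ell)$ away from $K$.

Consider the Euclidean catenoid
\[
T=\pm\tau_p\int_1^{|X|/\tau_p}(x^{2\kappa_p-2}-1)^{-1/2}dx .
\]
Let $\mathcal C_p$ be its image under the least rotation making $\{T=0\}$ parallel to the graph of $\ell_p$, followed by vertical translation by $\ell_p(0)$. For $\rho\le|X|\le4d$ its two ends are graphs
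\[
T=\ell_p\pm\Theta_p+\tO(\tau^2/r).
\]
By \eqref{fermi} and \eqref{expansion}, for $\rho\le|X|\le d/2$ the two sheets $t=\pm u^\pm$ are graphs
\[
T=\ell_p\pm\Theta_p+\tO(\tau r^{7/4}+\tau^2).
\]
Since $\tau=\rho^4$, the two pairs of graphs differ by $\tO(\tau\rho^{7/4})$ on $\rho\le|X|\le2\rho$.

Let $M$ be the invariant immersed hypersurface which agrees with $\mathcal C_p$ for $|X|\le\rho$, agrees with the sheets $t=\pm u^\pm$ outside the sets $|X|\le2\rho$, and interpolates between them by a cutoff at scale $\rho$. Its unit normal $\nu$ points up on the upper sheet and down on the lower one. For a pair $\mathbf B=(B^+,B^-)$ of affine families, let $w(\mathbf B)$ be the function on $M$ equal to $w(B^\pm)$ on the two sheets and to $0$ on the necks. Put $\mathbf B_0=(A-\ell,A+\ell)$.

Define $r$ on $M$ as before, using $|X|$ for $r_p$. For large $j$, the hypersurface $M$ has uniformly bounded geometry near each point $x$ after rescaling by $r(x)^{-1}$. Let $|v|_{i,x}$ be the $C^{i,1/2}$ norm of $v$ on a ball of small fixed radius about $x$ in the rescaled metric. For invariant functions put
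\[
\|v\|=\sup_xr(x)^{-3/2}|v|_{2,x},\qquad\|\omega\|'=\sup_xr(x)^{1/2}|\omega|_{0,x}.
\]
Let $\HH(v)$ be the weighted mean curvature of the normal graph of $v$ over $M$, and write $\HH(v)=\HH(0)+Jv+Q(v)$ with $J$ the linearization. Taylor's theorem in the rescaled metrics gives
\begin{equation}\label{quad}
\|Q(v)-Q(v')\|'\le C(\|v\|+\|v'\|)\|v-v'\|\qquad\text{for }\|v\|,\|v'\|\le c .
\end{equation}
Indeed, the rescaled graph function has size $r^{1/2}\|v\|$, so $Q(v)$ has size $r^{-1}(r^{1/2}\|v\|)^2$.

\begin{lem}\label{error}
$\|\HH(0)+w(\mathbf B_0)\|'\lesssim\tau^{17/16}$.
\end{lem}

\begin{proof}
On the sheets, \eqref{graph} and $u^\pm=\tO(\tau)$ give $\HH(0)-Lu^\pm=\tO(\tau^2r^{-3})$. This contributes $\lesssim\tau^2\rho^{-5/2}=\tau^{11/8}$ to the norm.

Next we claim that the mean curvature of $\mathcal C_p\cap\{|X|\le2\rho\}$ in $\gamma_p$ is $\tO(\tau)$. On this set $|T|\lesssim\tau\lesssim r$. Rescale by $r^{-1}$ near a given point. By \eqref{fermi} the rescaled metric differs from the Euclidean one by $\lesssim r^2$ in each $C^i$, so the two mean curvatures differ by $\lesssim r^2$. Where $r\lesssim\tau$, this proves the claim after scaling back. Elsewhere the rescaled catenoid is a small graph, of size $\lesssim\tau/r$, over the plane $\{T=0\}$. That plane is minimal in both metrics, so the difference improves to $\lesssim r^2\cdot\tau/r$. The claim follows, and this region contributes $\lesssim\tau\rho^{1/2}=\tau^{9/8}$.

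The interpolation changes the mean curvature by $\tO(\tau\rho^{-1/4})$. This contributes $\lesssim\tau\rho^{1/4}=\tau^{17/16}$.
\end{proof}

\noindent\textbf{The linearized equation.}
The next lemma is standard in gluing constructions; compare \cite{MP,FP}.

\begin{lem}\label{cat}
On a catenoid in $\R^{\kappa+1}$, $\kappa\ge2$, with $r$ the distance to its axis, the Jacobi operator $r^{3/2}C^{2,1/2}\to r^{-1/2}C^{0,1/2}$ has a bounded right inverse which commutes with the symmetries of the catenoid. Its norm does not depend on the scale.
\end{lem}

\begin{proof}
We use the Fredholm theory on manifolds with asymptotically Euclidean ends \cite{LM,MPl}. Since $3/2$ is not an integer, the operator is Fredholm, and it is surjective provided every Jacobi field which is $O(r^{2-\kappa-3/2})$ vanishes. Expand such a field in spherical harmonics.

The rotationally symmetric Jacobi fields are spanned by those of vertical translation and of dilation. One is odd and the other even under the reflection exchanging the ends, and neither decays. So no nonzero combination decays at both ends. Horizontal translation gives a positive solution of the radial equation in degree one, comparable to $r^{1-\kappa}$. It is a supersolution in every higher degree. The quotient of our coefficient by this solution tends to $0$ at both ends, so it vanishes by the maximum principle. This proves surjectivity.

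Normalize the waist radius to $1$, and choose the solution which is $L^2$-orthogonal on $\{r\le2\}$ to the finite dimensional kernel. This gives an equivariant right inverse. The last assertion follows by scaling.
\end{proof}

\begin{lem}\label{linear}
For large $j$ there is a linear map $\omega\mapsto(v,\mathbf B)$ on invariant functions with
\[
Jv=\omega+w(\mathbf B),\qquad\|v\|+|\mathbf B|\lesssim\|\omega\|' .
\]
\end{lem}

\begin{proof}
Identify $M\cap\{|X|\le3d\}$ with part of $\mathcal C_p$, projecting in the $T$ direction where $|X|\ge\rho$. Let $J_p$ be the Euclidean Jacobi operator of $\mathcal C_p$, and regard $\chi_p$ as a function of $|X|$ on $M$. At scale $r$ the ambient metric and weight are constant up to $O(d)$ in this region, and $M$ differs from $\mathcal C_p$ by $\lesssim\tau/\rho$. Thus
\begin{equation}\label{close1}
\|(J-J_p)v\|'\le Cd\,\|v\|\qquad\text{if $v$ is supported in }|X|\le2d .
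\end{equation}
It matters that no power of $j$ is lost here. Similarly, identifying each sheet with its projection to $S^n$,
\begin{equation}\label{close2}
\|(J-L)v\|'\lesssim(\tau/\rho)\|v\|\qquad\text{if $v$ is supported in }r\ge3\rho .
\end{equation}

Use Lemma \ref{cat} to solve $J_pv_p=\chi_p\omega$, and put $v_0=\sum\chi_pv_p$. The function
\[
\omega_1=\omega-\sum_p\big(\chi_p^2\omega+[J_p,\chi_p]v_p\big)
\]
vanishes where $|X|<d$, and $\|v_0\|+\|\omega_1\|'\le C\|\omega\|'$. By \eqref{close1},
\[
\|Jv_0-\omega+\omega_1\|'\le Cd\,\|\omega\|' .
\]

Regard $\omega_1$ as a pair of functions $\omega_1^\pm$ on $S^n$, one for each sheet. Their $C^{0,1/2}$ norms are $\lesssim\|\omega\|'$. Let $-B_p^\pm$ be the affine Taylor polynomial of $(L^{-1}\omega_1^\pm)/e_p$ at $p$. Then $\tilde v^\pm=L^{-1}\omega_1^\pm+\EE B^\pm$ satisfies
\[
L\tilde v^\pm=\omega_1^\pm+w(B^\pm),\qquad|\tilde v^\pm|_{2,x}\lesssim r(x)^2\|\omega\|',\qquad|B^\pm|\lesssim\|\omega\|' .
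\]
Let $\eta$ be a cutoff at scale $\rho$, equal to $0$ for $r\le3\rho$ and to $1$ for $r\ge4\rho$. Put $v_1=\eta\tilde v^\pm$ on the two sheets. We have $\|[L,\eta]\tilde v^\pm\|'\lesssim\rho^{1/2}\|\omega\|'$. With \eqref{close2} this gives
\[
\|J(v_0+v_1)-\omega-w(\mathbf B)\|'\le\big(Cd+j^C\tau^{1/8}\big)\|\omega\|'\le\tfrac12\|\omega\|' .
\]
A Neumann series finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{doubling}]
Given $v$, apply Lemma \ref{linear} to $\omega=-\HH(0)-w(\mathbf B_0)-Q(v)$. By Lemma \ref{error} and \eqref{quad}, this defines a contraction of the ball $\|v\|\le\tau^{33/32}$. Its fixed point satisfies
\begin{equation}\label{solved}
\HH(v)=w(\mathbf B-\mathbf B_0),\qquad\|v\|+|\mathbf B|\lesssim\tau^{17/16}.
\end{equation}

For fixed $j$, the pair $\mathbf B$ depends continuously on the parameters. Indeed, along a convergent sequence of parameters the hypersurfaces $M$ converge smoothly, and a subsequence of the functions $v$ converges in $C^2$. Each step in the proof of Lemma \ref{linear} passes to such limits, and the Neumann series converges uniformly. So the limit is the unique fixed point for the limiting parameters.

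We now choose the parameters so that $\mathbf B=\mathbf B_0$. This means that
\[
A'=A-\tfrac12(B^++B^-)\qquad\text{and}\qquad\ell'=\ell-\tfrac12(B^--B^+)
\]
both vanish. Consider the continuous map
\[
\Psi=\Big(\frac{4\,\partial_\zeta A'_l}{j\tau},\ \frac{A'_p(0)}{\Lambda\tau},\ \frac{\ell'}\tau\Big)
\]
on $\mathcal P$. By equivariance its first component lies in $\Xi'$, so its target has the same dimension as $\mathcal P$. Its zeros are exactly the parameters we want. By Lemma \ref{green} and \eqref{solved},
\[
\Psi=\Psi_0+o(1),\qquad\Psi_0=(Z,\,-\sigma_p\lambda_p^0,\,\ell/\tau),
\]
where $Z$ is the right side of \eqref{force} without the $o(1)$. The map $\Psi_0$ depends on $j$ only through $\beta\in[0,1]$.

At a zero of $\Psi_0$ we have $\sigma=0$ and $\ell=0$. When $\sigma=0$,
\[
Z=\frac{\GG(a,a)}{b(a)}\big(\mathcal S(\xi)-ikY(a)\big).
\]
As $\Xi'=\Xi\oplus i\R$, this vanishes only if $\xi=0$ and $Y(a)=0$. So $|\Psi_0|\ge c$ on $\partial\mathcal P$. Scaling $\sigma$ to zero inside $Z$, and then deforming the positive factors to $1$, creates no zeros on $\partial\mathcal P$. It turns $\Psi_0$ into a product of the maps $\mathcal S$, $-kY$, $-\sigma$ and $\ell/\tau$. Each has degree $\pm1$, by the choice of $\epsilon_0$ and Lemma \ref{radial}. Hence $\Psi$ has a zero for all large $j$. There $\HH(v)=0$, so the graph of $v$ is a closed $f$-minimal hypersurface, smooth by elliptic regularity.

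At this zero $|A|+|\ell|\lesssim\tau^{17/16}$. By Lemma \ref{green}, $u^\pm\ge cj\tau$ where $r\ge\rho$, so the sheets of $M$ lie on opposite sides of $\{t=0\}$. The necks are catenoids with waist radius at least $c\tau$, and the interpolation moves their ends by $o(\tau)$. Thus $M$ is embedded and is equivariantly isotopic to the rounded boundary of $E\times[-1,1]$. By \eqref{solved}, $|v|=o(\tau)$, and $|\nabla v|+r|\nabla^2v|=o(1)$. So the normal graphs of $sv$, $0\le s\le1$, are all embedded. Finally, the curvature at the waist of a ring neck is at least $c/\tau$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{many} and \ref{sphere}.}

Compactify $S^n\times\R$ to $S^{n+1}$ by adding a point at each end. The following arguments take place in $S^{n+1}$ and apply to both choices of $f$, so they prove Theorem \ref{sphere} along with the other two.

A hypersurface from Theorem \ref{doubling} has two sides, $\Omega_{int}\cong E\times[-1,1]$ and $\Omega_{ext}$. The second is the union of two balls and the product of $[-1,1]$ with a tubular neighborhood of $K$. So $\Omega_{ext}$ is homotopy equivalent to the unreduced suspension of $K$. In particular its fundamental group is free, of rank one less than the number of components of $K$.

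For Theorem \ref{main} we need an invariant of embeddings $M\cong\Sigma_g\times S^1\subset S^4$. Choose a fiber $\{x\}\times S^1$. Along it take the loop of frames of $S^4$ formed by the tangent to the fiber, a fixed basis of $T_x\Sigma_g$, and a normal to $M$. Each component of the frame bundle of $S^4$ has fundamental group $\Z_2$. Let $\varepsilon(M)\in\Z_2$ be the class of this loop. This is the familiar framing obstruction from the theory of spun and twist spun knots \cite{G,Z}.

\begin{lem}\label{invariant}
If $g\ge2$, then $\varepsilon(M)$ does not depend on the product structure, and it is preserved by diffeomorphisms of $S^4$.
\end{lem}

\begin{proof}
Let $\phi$ be a diffeomorphism of $S^4$ with $\phi(M)=M'$, and fix product structures on both. By Waldhausen's theorem \cite{W1}, every diffeomorphism of $\Sigma_g\times S^1$ with $g\ge2$ is isotopic to one taking fibers to fibers. By isotopy extension we may assume that $\phi|_M$ does so.

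Then $d\phi$ takes the loop of frames for $M$ to the loop for $M'$, up to reparametrization and multiplication by a loop of block triangular matrices. The diagonal blocks are a nonzero scalar, the derivative at $x$ of the induced map of $\Sigma_g$, and another nonzero scalar. The middle block is constant, so this loop of matrices is contractible. Reversing the direction of a loop does not change its class in $\Z_2$. Hence $\varepsilon(M)=\varepsilon(M')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $g\ge2$, and let $M^{(q)}$ be the hypersurface given by case (I) for large $q$. Every orbit of $G$ in $\{z\ne0\}\subset S^3$ is free and meets the open hemisphere $\{z>0\}$ exactly once. Since $K$ contains $\{z=0\}$, we get $E\cong P\times S^1$, where $P=E\cap\{z>0\}$ is a disc with $g$ holes. Therefore
\[
\Omega_{int}\cong H_g\times S^1,\qquad M^{(q)}\cong\Sigma_g\times S^1,
\]
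and the fibers are the orbits of $G$. The exterior has the homotopy type of the suspension of $g+1$ disjoint circles, whatever $q$ is. This proves (1).

The loop of frames defining $\varepsilon(M^{(q)})$ is obtained by moving one frame by $G$. Its class is that of the loop $\operatorname{diag}(e^{i\vartheta},e^{iq\vartheta},1)$ in $SO(5)$. So
\[
\varepsilon(M^{(q)})=1+q\pmod2 .
\]
The spin of any surface is swept out in the same way by $\operatorname{diag}(e^{i\vartheta},1,1)$, so it has $\varepsilon=1$. By Lemma \ref{invariant}, if $q$ is odd then no diffeomorphism of $S^4$ takes $M^{(q)}$ to a spin. This proves (3).

Now let $q$ be even. Up to isotopy,
\[
M^{(q)}=\{(e^{i\vartheta}x,e^{iq\vartheta}y):(x,y)\in F,\ \vartheta\in\R\},
\]
where $F\subset(0,\infty)\times\C$ is the boundary of a thickening of $P$, and so is a standard surface of genus $g$. Any isotopy of $F$ sweeps out an isotopy of $M^{(q)}$. So we may assume that $F$ lies in a small round ball centered on the axis $\{y=0\}$. The rotations $y\mapsto e^{iq\vartheta}y$ of this ball form a contractible loop in $SO(3)$. A contraction of the loop gives an isotopy from $M^{(q)}$ to the spin of $F$, which proves (2).

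Take $M_0=M^{(q)}$ with $q$ even, and $M_1=M^{(q)}$ with $q$ odd. For odd $q$ the same argument deforms the loop of rotations to a single full turn, so all odd $q$ give one isotopy class. The curvature of $M^{(q)}$ is unbounded as $q\to\infty$, so each class contains infinitely many noncongruent examples.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Let $M^{(k,j)}$ be the hypersurface given by case (II). The spheres $\{z=z_l\}$ bound the discs $\{z\in[1,\infty)z_l\}$ in $S^n$, and these discs are disjoint. The isolated points of $K$ can be moved off them by an isotopy. So $K$ is a trivial link of $kj$ spheres of codimension two, together with $j$ points. Hence $E$ is the interior connected sum of $kj$ copies of $S^1\times D^{n-1}$ and $j$ copies of $D^n$.

The double of a connected sum of $m$ connected oriented manifolds with nonempty boundary is the connected sum of their doubles and $m-1$ copies of $S^1\times S^{n-1}$. Since $M^{(k,j)}$ is the double of $E$,
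\[
M^{(k,j)}\cong\#_{(2k+1)j-1}(S^1\times S^{n-1}).
\]
Since $n\ge3$, the groups $\pi_1(\Omega_{int})$ and $\pi_1(\Omega_{ext})$ are free of ranks $kj$ and $(k+1)j-1$ respectively.

Let $g+1$ be a sufficiently large common multiple of $3,5,\dots,2N+1$. For $k=1,\dots,N$ put $j_k=(g+1)/(2k+1)$. All the hypersurfaces $M^{(k,j_k)}$ are diffeomorphic to $\#_g(S^1\times S^{n-1})$. The smaller of the two ranks is $\frac k{2k+1}(g+1)$, which is strictly increasing in $k$. So no homeomorphism of $S^{n+1}$ takes one of these hypersurfaces to another.
\end{proof}

\section{Concluding Remarks.}

The proofs in \cite{L,MW} have two steps. The geometric step shows that the fundamental group of the surface surjects onto that of each side. The topological step is Waldhausen's uniqueness theorem for Heegaard splittings of $S^3$ \cite{W2}. All our examples have the surjectivity property, as one sees from the description of their sides, so it is the second step which has no higher dimensional counterpart. In Theorem \ref{many} the handles can be shared between the two sides in different ways. Theorem \ref{main} shows that fixing the diffeomorphism type of one side and the homotopy type of the other does not restore uniqueness.

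Case (I) of Theorem \ref{doubling} also shows that $\Sigma_g\times S^1$ embeds minimally in $S^4$ for every $g\ge1$, which adds the even genera to the result of \cite{TW}.

Two questions remain. Can a single closed manifold embed as a self shrinker in infinitely many isotopy classes? And must a self shrinker in $\R^4$ diffeomorphic to $S^3$ be isotopic to the round sphere? The second is a special case of the smooth Schoenflies problem, and the invariants used here say nothing about it.

\end{document}
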